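\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fy}{\mathfrak y}
\newcommand{\ff}{\mathbf f}
\newcommand{\ww}{\mathbf w}
\newcommand{\nn}{\mathrm n}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\title[Twists of $\GL(3)\times\GL(2)$ $L$-functions to arbitrary modulus]
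{A hybrid subconvexity bound for twists of\\ $\GL(3)\times\GL(2)$ $L$-functions to arbitrary modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L(1/2+it,\pi\times f\times\chi)\ll (M(1+|t|))^{3/2-3/20+\varepsilon}$ for fixed cusp forms $\pi$ on $\GL(3)$ and $f$ on $\GL(2)$ of level one, and every primitive Dirichlet character $\chi$ of any modulus $M$. In the hybrid bound of Huang and Xu, this raises the saving in the $M$-aspect from $1/16$ to $3/20$ and removes the assumption that $M$ is prime.
\end{abstract}

\maketitle

\section{Introduction}

An automorphic $L$-function of analytic conductor $\mathcal C$ is $O(\mathcal C^{1/4+\varepsilon})$ on the critical line, and the subconvexity problem asks for a smaller exponent. When a fixed form is twisted by $\chi(n)n^{-it}$, one would like a saving that depends only on the size of the conductor, and not on how it is spread over the places. We obtain such a saving for $\GL(3)\times\GL(2)$.

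Let $\pi$ be a Hecke--Maass cusp form for $\SL(3,\Z)$ with coefficients $A(m,n)$. Let $f$ be a Maass or holomorphic Hecke cusp form for $\SL(2,\Z)$ with eigenvalues $\lambda_f(n)$. For a primitive character $\chi$ modulo $M$ put
\[
 L(s,\pi\times f\times\chi)=\sum_{m,n\ge1}\frac{A(m,n)\lambda_f(n)\chi(m^2n)}{(m^2n)^s},\qquad \Re s>1 .
\]
The convexity bound at $s=1/2+it$ is $(M(1+|t|))^{3/2+\varepsilon}$. The first improvements for $L$-functions of this type, by Li \cite{Li} and Blomer \cite{Blo}, rely on the positivity of central values and require self-duality; see \cite{GHLN} for later progress. For general $\pi$, Munshi \cite{Mun} treated the $t$-aspect, where Lin--Sun \cite{LS} then saved $3/20$ in the exponent. Sharma \cite{Sha} saved $1/16$ for prime $M$, and Lin--Michel--Sawin \cite{LMS} extended this to trace functions. Prime powers and suitable products of two primes were considered by Kumar--Mallesham--Singh \cite{KMS} and Sun--Yu \cite{SY}. For prime $M$, Huang--Xu \cite{HX} combined the two aspects and showed that
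\begin{equation}\label{eq:HX}
 L(1/2+it,\pi\times f\times\chi)\ll M^{3/2-1/16+\varepsilon}(1+|t|)^{3/2-3/20+\varepsilon}.
\end{equation}
We prove the following.

\begin{theorem}\label{thm:main}
Let $M\ge1$ be any integer, let $\chi$ be a primitive character modulo $M$, and let $t\in\R$. Then
\[
 L(1/2+it,\pi\times f\times\chi)\ll_{\pi,f,\varepsilon}\big(M(1+|t|)\big)^{3/2-3/20+\varepsilon}.
\]
\end{theorem}

\begin{remark}
For prime $M$ this improves \eqref{eq:HX} by the factor $M^{7/80}$, for all $t$. For $M=1$ it recovers the bound of \cite{LS}. Han \cite{Han} has recently proved the exponent $9/7$ in the $\GL(2)$ spectral aspect, and remarks that the method should extend to the $t$-aspect. That would be stronger than Theorem \ref{thm:main} for bounded $M$.
\end{remark}

\begin{remark}
A natural target is the exponent $5/4$, known from \cite{Blo} for self-dual $\pi$ and quadratic $\chi$ of prime modulus. We do not reach it. As the sketch below shows, even an optimal form of our fourth moment estimate would give only $4/3$.
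\end{remark}

We do not use the delta method. We start from the Rankin--Selberg period, amplify in the sense of Duke--Friedlander--Iwaniec \cite{DFI}, and apply the Cauchy--Schwarz inequality on $\GL(3)$. This leads to the geometric side of a relative trace formula, as in the work of Nelson \cite{Nel1,Nel2}, Hu--Nelson \cite{HN} and Yang \cite{Yang}. The $\GL(3)$ form is removed by the Sobolev trace argument of Bernstein--Reznikov \cite{BR}. What is new is the treatment of the geometric side. We need the orbital integrals only in mean square, so no character sum or oscillatory integral has to be evaluated. This is why the shape of $M$ plays no role. The price is a fourth moment on $\GL(2)$. We reduce it to a counting problem, and solve that by covering lattice points with planes, an idea of Heath-Brown \cite{HB} (see also \cite{BHB}).

\subsection{Sketch of the proof}
Take $t=0$ and $M$ prime, and write $\mathbb E$ for an average. With an amplifier $(a_\ell)$ on the primes $\ell\asymp L$, the square of the $L$-value is essentially bounded by
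\[
 \frac{M^3}{L}+\frac{M^2}{L^2}\sum_{\ell,\ell'}a_\ell\overline{a_{\ell'}}\sum_{n\le L^2}\ \mathop{\mathbb E}_{\xi\bmod M}\mathcal K\Big(\xi,\frac n{\ell\ell'}\Big)\mathop{\mathbb E}_{a\bmod n}L\Big(\xi,\frac an\Big)\overline{L\Big(\xi,\frac{a'}n\Big)} .
\]
Here $L(\xi,a/n)$ is the central value of $\sum\lambda_f(m)\xi(m)e(am/n)m^{-s}$ for a Dirichlet character $\xi$, and $a\mapsto a'$ is a permutation. All we know about the local factor $\mathcal K$ is that its mean square over $\xi$ and over the residues modulo $M$ is bounded. If $L^4\ge M$, no residue class contains more than its share of the fractions $n/\ell\ell'$. So the second term is at most $M^2L^2\mathcal F^{1/2}$, where $\mathcal F$ is the mean of $|L(\xi,a/n)|^4$.

The values of $f$ at the Hecke neighbours of a point form a bounded function $v$ on $\mathbb P^1(\mathbb F_M)$. Each $a/n$ determines two rational points $x,y$ of height about $L$, and $L(\xi,a/n)$ is a Mellin transform of $v$ along the torus fixing $x$ and $y$. Its fourth moment over $\xi$ is the sum of $\Phi(\sigma)=|\mathbb E_P\,v(P)v(\sigma P)|^2$ over the involutions $\sigma$ that exchange $x$ and $y$. There are only $M^2$ involutions in all, and $\sum_\sigma\Phi(\sigma)\approx M$. We show that for $L=M^{3/10}$, apart from a few exceptions, an involution exchanges at most $M^{2/5}$ of the $L^4$ pairs. Hence $\mathcal F\ll M^{1/5}$, and both terms above are $M^{27/10}$.

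\subsection{Plan for this paper}
Test vectors are constructed in \S\ref{sec:prelim}, and \S\ref{sec:red} reduces the theorem to a bound for a period, Proposition \ref{prop:main}. In \S\ref{sec:cauchy} we pass to orbital integrals. The degenerate ones are bounded in \S\ref{sec:deg}. The fourth moment is estimated in \S\ref{sec:fourth} and applied to the regular ones in \S\ref{sec:reg}. We conclude in \S\ref{sec:end}.

\medskip
\textbf{Notation.}
Put
\[
 T=1+|t|,\qquad Q=MT,\qquad L=Q^{3/10},
\]
and assume that $Q$ is large. We write $A\lle B$ for $A\ll_\varepsilon Q^\varepsilon B$. Implied constants may depend on $\pi$ and $f$, but in local estimates they do not depend on the prime. We often use that $\prod_{p\mid M}O(1)\lle1$, and that there are $\lle1$ integers $d\le Q^{O(1)}$ with $d\mid M^\infty$. For an integer $n\neq0$, we write $n^\flat$ for the part of $|n|$ prime to $M$.

\section{Pre\-lim\-i\-nar\-ies}\label{sec:prelim}

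\subsection{Groups and lattices}
Let $G=\PGL_3$, and embed $H=\GL_2$ by $h\mapsto\diag(h,1)$. Put $[G]=G(\Q)\backslash G(\A)$, and similarly for $H$. For a column $b$ and a row $c$ let
\[
 u(b)=\begin{pmatrix}1_2&b\\&1\end{pmatrix},\quad \bar u(c)=\begin{pmatrix}1_2&\\c&1\end{pmatrix},\quad
 a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\quad \nn(x)=\begin{pmatrix}1&x\\&1\end{pmatrix}.
\]
Put $N=\{\nn(x)\}$ and $\mathbf T=\{a(y)\}$. Let $K_v\subset G_v$ and $K'_v\subset H_v$ be $G(\Z_p)$ and $H(\Z_p)$, or $\SO(3)$ and $\SO(2)$. Haar measures at $p$ give volume one to the integral points. On vectors and matrices we use the maximum norm at $p$ and the Euclidean norm at $\infty$.

Let $S$ consist of $\infty$ and the primes dividing $M$. Define an idele $\fc$ by $\fc_\infty=T$, $\fc_p=p^{-k}$ for $p^k\Vert M$, and $\fc_p=1$ otherwise. Put $C_v=|\fc|_v$, so that $\prod_{v\in S}C_v=Q$. A subset of $G_S$, $H_S$ or $\Q_S^2$ is called \emph{bounded} if it lies in a fixed compact set at $\infty$ and in the integral points at each $p\mid M$. We let $\mathcal H=\mathcal H_\infty\times\prod_{p\mid M}K'_p$ denote a bounded neighbourhood of $1$ in $H_S$, which may be enlarged from line to line.

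We use two standard facts about a lattice $\Gamma$ and a symmetric convex body $\mathcal B$. If $\Gamma\cap\mathcal B$ spans the space, it has $O(\operatorname{vol}\mathcal B/\det\Gamma)$ elements. Hence in the plane
\begin{equation}\label{eq:lattice}
 \Gamma\cap\mathcal B\text{ contains }O(1+\operatorname{vol}\mathcal B/\det\Gamma)\text{ pairwise non-proportional vectors.}
\end{equation}

\subsection{Automorphic forms}
We have $\lambda_f(n)\ll n^{7/64+\varepsilon}$ by Kim--Sarnak \cite{Kim}. Rankin--Selberg theory for the symmetric square gives
\begin{equation}\label{eq:l4}
 \sum_{n\le X}|\lambda_f(n)|^4\ll X^{1+\varepsilon}.
\end{equation}
The letters $\ell,\ell'$ always denote primes in $[L,2L]$ not dividing $M$. Let $\mathcal T_\ell$ be the characteristic function of $K_\ell\diag(\ell,1,1)K_\ell$, and write its eigenvalue on $\pi$ as $\ell\,\overline{a_\ell}$. Then $|a_\ell|=|A(1,\ell)|\ll\ell^{5/14}$, and only $O(1)$ primes in $[L,2L]$ divide $M$. So the prime number theorem for $\pi\times\tilde\pi$ (see \cite{LWY}, and \cite{RS} for the higher prime powers) gives
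\begin{equation}\label{eq:amp}
 L^{1-\varepsilon}\ll\mathcal A:=\sum_\ell|a_\ell|^2\ll L .
\end{equation}

Let $\psi$ be the standard character of $\A/\Q$. We realize $\pi_v$ in its $\psi$-Whittaker model, and the local components of $f$ in their $\bar\psi$-Whittaker models. The norms given by $\int_{N_v\backslash H_v}|W|^2$ and $\int|W'(a(y))|^2d^\times y$ are invariant \cite{Ber,Bar}. In particular $W\in\pi_v$ is determined by its restriction to $H_v$. Every smooth $\psi$-equivariant function on $H_v$ with compact support modulo $N_v$ is such a restriction; see \cite{Jac} for $v=\infty$.

\subsection{The $\GL(2)$ vector}
Let $\ff$ be the adelization of $f$, with Whittaker function $\prod W_v^\circ$ and $W_p^\circ(1)=1$. Let $\omega$ be the Hecke character attached to $\chi(n)n^{-it}$. Put
\[
 F(h)=\omega(\det h)\,\ff(h\,a(\fc^{-1})),\qquad W'_v(h)=\omega_v(\det h)W_v^\circ(h\,a(\fc_v^{-1})).
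\]
For a smooth vector $w$ at $\infty$, let $\ff_w$ be the cusp form obtained from $\ff$ on replacing $W^\circ_\infty$ by $w$.

\begin{lemma}\label{lem:horo}
Let $\phi\in C_c^\infty(\R)$, and extend it to $\Q_S$ by the characteristic functions of the $\Z_p$. For all $g\in H(\A)$ and $R\in\Q_S^\times$,
\[
 \int_{\Q_S}\ff_w(g\,\nn(Rz))\phi(z)\,dz\lle\prod_{v\in S}\max(1,|R|_v)^{-1/4}.
\]
The implied constant is bounded by continuous seminorms of $w$ and $\phi$.
\end{lemma}

\begin{proof}
The integration multiplies the Kirillov function at $p$ by $1_{|Ry|_p\le1}$. Suppose that $|R|_p=p^i>1$. For $m\ge i$ we have $\lambda_f(p^m)=\lambda_f(p^i)\lambda_f(p^{m-i})-\lambda_f(p^{i-1})\lambda_f(p^{m-i-1})$. So the result is a combination of two translates of $W^\circ_p$, with coefficients $O(p^{-i/3})$.

At $\infty$ the Kirillov function is multiplied by $\hat\phi(Ry)$. We have $(y\partial_y)^jw(a(y))\ll\min(|y|^{1/3},|y|^{-1})$. So a smooth dyadic piece $|y|\asymp Y$ is a translate of a function with fixed compact support in $\R^\times$, whose derivatives are $O(\min(Y^{1/3},Y^{-1})(1+|R|_\infty Y)^{-1})$. Since $\sup|\ff_w|$ is a continuous seminorm of $w$, summing over $Y$ proves the lemma.
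\end{proof}

For $\kappa\in K_v'$ the Iwasawa decomposition gives
\begin{equation}\label{eq:Wprime}
 |W'_v(a(y)\kappa)|=|W^\circ_v(a(y/U))|,\qquad |U|_v=C_v\|(\kappa_{21}/\fc_v,\kappa_{22})\|^2 .
\end{equation}
Let $\rho(y)=(1+|y|_\infty/T)^{-10}\prod_{v\in S}(|y|_v/C_v)^{1/2}$ if $|y|_p\le C_p$ for all $p\mid M$, and $\rho(y)=0$ otherwise. Partition $\Q_S$ into translates $I$ of $[0,1)\times\prod_{p\mid M}\Z_p$.

\begin{lemma}\label{lem:cell}
Let $\lambda$ be a positive measure on $\Q_S^\times$. Let $|\theta(y,h)|\le1$, where $\theta$ depends on $h$ only through $\det h$. Then
\[
 \int_{K'_S}\int_{\mathcal H}\Big|\int W'_S(a(y)\kappa)\overline{W'_S(a(y)\kappa h)}\,\theta(y,h)\,d\lambda(y)\Big|^2dh\,d\kappa\lle\sum_I\Big(\int_I\rho\,d\lambda\Big)^2 .
\]
For $d\lambda=(1+|y|_S)^\varepsilon d^\times y$ the right side is $O(Q^{-1+3\varepsilon})$.
\end{lemma}

\begin{proof}
We have $W_v^\circ(a(y))\ll|y|^{1/3}$, with vanishing or rapid decay for $|y|>1$. Integrating \eqref{eq:Wprime} over $\kappa_{22}$ gives
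\[
 \int_{K'_S}|W'_S(a(y)\kappa)|^2d\kappa+\int_{\mathcal H}|W'_S(a(y)h)|^2dh\lle\rho(y).
\]
Put $h'=\kappa h$, replace $h'$ by $\nn(s)h'$, and average over bounded $s\in\Q_S$. For any function $g$ we have $\int|\int\psi(sy)g(y)\,d\lambda|^2ds\ll\sum_I(\int_I|g|\,d\lambda)^2$. Now apply Cauchy's inequality on each $I$, and integrate over $\kappa$ and $h'$. The last claim is a direct computation.
\end{proof}

\subsection{The $\GL(3)$ vector}
Write $h=\nn(x)\diag(a_1,a_2)\kappa$. For $p\mid M$ let $\Omega_p$ be the characteristic function of $|a_1|=C_p^2$, $|a_2|=C_p$. Let $\Omega_\infty=\Omega_0(|a_1|/T^2,|a_2|/T)$, with a fixed non-zero $\Omega_0\ge0$ in $C_c^\infty(\R_{>0}^2)$. For $v\in S$ define $W_v\in\pi_v$ by
\[
 W_v|_{H_v}=C_v^{1/2}\,\overline{W'_v}\,\Omega_v .
\]
The measure on $N_v\backslash H_v$ is $|a_2/a_1|\,d^\times a_1d^\times a_2\,d\kappa$. By \eqref{eq:Wprime} we have $\|W_v\|\ll1$, and $Z_v(s)=\int_{N_v\backslash H_v}W_vW'_v|\det|^s$ satisfies
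\begin{equation}\label{eq:Z}
 Z_v(0)\asymp C_v^{-1/2},\qquad Z_v(s)\ll C_v^{3\Re s-1/2}.
\end{equation}

Call a vector of $\pi_\infty$ \emph{standard} if its restriction to $H_\infty$ is a sum of $O(1)$ functions $T^{1/2-\deg D}\,\overline{DW'_\infty}\,\Omega$. Here $D$ is a fixed monomial in the enveloping algebra of $H_\infty$. The function $\Omega$ on $N_\infty\backslash H_\infty$ is supported in $\operatorname{supp}\Omega_\infty$, and all its right derivatives are $O(1)$. Standard vectors have norm $O(1)$. The use of Casimir elements in the next proof follows \cite{Nel2}.

\begin{lemma}\label{lem:freq}
\textup{(i)} If $p^k\Vert M$, then $W_p$ is fixed by the principal congruence subgroup of level $p^k$.

\textup{(ii)} For each elementary matrix $E_{ij}\in\mathfrak{gl}_3$, the operator $T^{-1}E_{ij}$ maps standard vectors to standard vectors.
\end{lemma}

\begin{proof}
(i) Realize the unramified principal series $\pi_p$ on the flag variety. The upper unipotent group modulo $p^k$ acts freely on the big cell. So there is a non-zero vector $W$ of level $p^k$ on which the integral upper unipotent matrices act by $\psi(\fc_p(n_{12}+n_{23}))$.

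Suppose that $W(h)\ne0$. The action of $u(\Z_p^2)$ shows that the bottom row of $h$ lies in $(0,\fc_p)+\Z_p^2$. The action of $\nn(\Z_p)$ then shows that $h\in N_p\diag(\fc_p^2,\fc_p)\kappa$ with $\kappa\equiv1\bmod p^k$. Since $W'_p$ is invariant under such $\kappa$, the vector $W_p$ is a linear combination of $K_p'$-translates of $W$.

(ii) This is clear for $i,j\le2$ and for $E_{33}$. The element $E_{i3}$ acts as multiplication by $2\pi\sqrt{-1}\,h_{2i}$, so only the $E_{3i}$ remain. Let $\mathcal W(W)=W(1)$. Then $\mathcal W E_{13}=0$, while $\mathcal WE_{12}$ and $\mathcal WE_{23}$ are non-zero multiples of $\mathcal W$.

Write the quadratic and cubic Casimir elements, which act by scalars, in a Poincar\'e--Birkhoff--Witt basis ordered upper, lower, diagonal. Only monomials of weight zero occur. These are diagonal monomials, the $E_{ij}E_{ji}$ with $i<j$ times at most one diagonal factor, $E_{13}E_{21}E_{32}$, and $E_{12}E_{23}E_{31}$. The quadratic element contains $E_{23}E_{32}$, and the cubic one contains $E_{12}E_{23}E_{31}$. Solving successively, we find $\mathcal WE_{3j}=\mathcal WY_j$, where
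\[
 Y_2=P_0E_{21}+P_2,\qquad Y_1=E_{21}P_1+P_3,
\]
and $P_d$ is a fixed polynomial of degree at most $d$ in $E_{11},E_{22}$. For $h=\diag(a_1,a_2)\kappa$ it follows that
\[
 (E_{3i}W)(h)=\sum_{j=1,2}(\kappa^{-1})_{ij}\,a_j^{-1}\big((\operatorname{Ad}(h^{-1})Y_j)W\big)(h).
\]
On $\operatorname{supp}\Omega_\infty$ we have $|a_j|\asymp T^{3-j}$, and conjugation multiplies $E_{21}$ by $a_1/a_2\asymp T$. So the $j$-th term is $T^{j-3}\cdot T^{4-j}=T$ times a standard vector.
\end{proof}

Let $W^*_\infty$ be any standard vector, and $W_p^*=W_p$. Put $\fm_v(g)=\langle\pi_v(g)W_v^*,W_v^*\rangle$, $\fm=\prod_{v\in S}\fm_v$, and
\[
 \mathfrak M_v(g)=\sup_{\|b\|\le1/C_v}\int_{\mathcal H_v}|\fm_v(gu(b)h)|^2dh .
\]

\begin{lemma}\label{lem:coef}
Let $b$ and $c$ run over bounded sets. For all $g\in G_v$,
\begin{equation}\label{eq:coef}
 \int\mathfrak M_v(gu(b))\,db\ll C_v^{-3},\qquad \int\int_{\mathcal H_v}|\fm_v(\bar u(c)h)|^2dh\,dc\ll C_v^{-3}.
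\end{equation}
In particular $\int_{\mathcal H_v}|\fm_v(gu(b)h)|^2dh$ is $O(C_v^{-1})$, and its integral over the bounded $b$ on a line is $O(C_v^{-2})$.
\end{lemma}

\begin{proof}
We use the following case of the orthogonality relations of Duflo--Moore \cite{DM}:
\begin{equation}\label{eq:DM}
 \int_{\Q_v^2}\int_{H_v}|\langle\pi_v(u(b)h)W_1,W_2\rangle|^2dh\,db\asymp\|W_1\|^2\int_{N_v\backslash H_v}\frac{|W_2|^2}{|\det|}.
\end{equation}
To prove it, write the points of $N_v\backslash H_v$ as $a(y)g_\eta$, where $g_\eta$ has bottom row $\eta$. The measure is proportional to $|\det|^{-1}d^\times y\,d\eta$, and $u(b)$ acts by $\psi(\eta b)$. Plancherel's formula in $b$ turns the left side into
\[
 \iint\Big|\int W_1(a(y)g_\eta h)\overline{W_2(a(y)g_\eta)}\,\frac{d^\times y}{|y\det g_\eta|}\Big|^2dh\,d\eta .
\]
Put $g_\eta h=\nn(x)h'$ and apply Plancherel's formula in $x$. This gives \eqref{eq:DM}. On compact sets we may exchange the roles of $W_1$ and $W_2$ by inversion. Since $W_v^*$ is supported on $|\det|\asymp C_v^3$, the first bound in \eqref{eq:coef} follows. The supremum is handled by Lemma \ref{lem:freq}, together with Sobolev's inequality at $\infty$.

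For the second bound we apply \eqref{eq:DM} to $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element.

Let $v=p$ with $p^k\Vert M$. It suffices to show that $\widetilde W_p|_{H_p}$ is supported on $|\det|=C_p^3$. Let $\pi'$ be an irreducible generic representation of $H_p$ whose zeta integrals against $W_p$ are not all zero. By the equivariance of $W_p$, the twist $\pi'\otimes\bar\omega_p$ has conductor exponent at most $k$ and unramified central character. So its depth is less than that of $\omega_p$, unless $k=1$ and it has an Iwahori-fixed vector. In either case $\pi'$ has conductor $C_p^2$ and trivial $L$-factor. Hence $\gamma(s,\pi_p\times\pi',\psi)$ is a constant times $C_p^{-6s}$. By the local functional equation \cite{JPSS2}, the integral of $\widetilde W_p|\det|^s$ against any Whittaker function of any irreducible generic representation is a constant times $C_p^{3s}$. Such integrals separate functions \cite[\S3]{JPSS1}, which proves the claim.

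Let $v=\infty$. The element $D=E_{23}^2E_{12}+E_{13}E_{23}(E_{11}-E_{22})-E_{13}^2E_{21}$ acts on $W|_{H_\infty}$ as multiplication by a non-zero constant times $\det h$. Its image $\widetilde D$ under $X\mapsto-{}^tX$ acts in the same way on $\widetilde W|_{H_\infty}$. Let $\xi_H$ denote the upper left block of a $3\times3$ matrix $\xi$. The symbol of $D$ vanishes at $\xi$ exactly when $e_3$ is not a cyclic vector. If $\xi$ is also nilpotent, then some non-zero covector kills both $e_3$ and the image of $\xi$, so $\det\xi_H=0$. By transposition the same conclusion holds for $\widetilde D$.

Let $\mathcal Z$ be a central element for $H_\infty$ with symbol $\det\xi_H$. By the Nullstellensatz there is an $m$ such that $\mathcal Z^m=\widetilde DX+X'$ on $\pi_\infty$, with $\deg X\le2m-3$ and $\deg X'\le2m-1$. Now $\mathcal Z$ acts on $\overline{W'_\infty}$ by the scalar $-T^2+O(T)$. So $\mathcal Z+T^2$ maps a standard vector to $T$ times a standard vector. Hence every standard vector equals $T^{-3}\widetilde DW_1+T^{-1}W_2$, with $W_1,W_2$ standard. Applying this twice, we may write $W^*_\infty=T^{-3}\widetilde DW_1+T^{-2}W_2$. The second term contributes $O(T^{-4})$ trivially. By \eqref{eq:DM} and Cauchy's inequality, the first contributes $\ll T^{-6}\|W_1\|\,\|\widetilde DW_1\|\ll T^{-3}$.
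\end{proof}

\subsection{Hecke operators}
For $g\in G$ let $e(g)=gE_{33}g^{-1}$. Let $E(g)$ be its upper left $2\times2$ block, and put $\nu(g)=\operatorname{tr}E(g)=1-g_{33}(g^{-1})_{33}$. The function $\nu$ is bi-invariant under $H$. If $\nu(g)\neq1$, then $g=\bar u(c)u(b)h$ with $h\in H$, and
\begin{equation}\label{eq:e}
 \nu(g)=-cb,\qquad e(g)=\begin{pmatrix}-bc&b\\-(1-\nu)c&1-\nu\end{pmatrix}.
\end{equation}
Let $\mathcal T_\ell^*(g)=\mathcal T_\ell(g^{-1})$, and regard $\varphi=\varphi_{\ell,\ell'}=\mathcal T_\ell*\mathcal T^*_{\ell'}$ as a function $\prod\varphi_p$ on $G(\A^S)$. We always write $j=\ell\ell'$.

\begin{lemma}\label{lem:hecke}
For $p\notin S$, the integral $\int_{H_p}\varphi_p(gh)\,dh$ vanishes unless $\|e(g)\|\le|j|_p^{-1}$. It is at most $1$ if $p\nmid j$, and it is $O(|j|_p^{-1}\|e(g)\|^{-1})$ if $p\mid j$.
\end{lemma}

\begin{proof}
For $\varphi_p=1_{K_p}$ this is clear. Let $x$ be a primitive multiple of $e_3$ in the lattice $g^{-1}\Z_p^3$, and $y$ a primitive multiple of ${}^te_3$ in the dual lattice. Then $\|e(g)\|=|yx|^{-1}$. Convolution with $\mathcal T_p$ sums over the $p^2+p+1$ sublattices of index $p$. The vector $x$ is replaced by $px$ for all but $p+1$ of them, and $y$ is replaced by $y/p$ for just one. So $\|e(g)\|$ is multiplied by $p$, $1$ or $p^{-1}$ for $O(p^2)$, $O(p)$ or $O(1)$ of them respectively. The same holds for $\mathcal T_p^*$ by duality. The lemma follows on applying this once or twice.
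\end{proof}

\section{Reduction}\label{sec:red}

For $W\in\pi_S$ let $\phi_W$ be the cusp form whose Whittaker function is $W$ at $S$, and the normalized spherical one elsewhere. Fix $V\in C_c^\infty(\R_{>0})$ with $\sum_{Y\in2^\Z}V(x/Y)=1$. Put $F_Y(h)=F(h)V(|\det h|/Y)$ and
\[
 \mathcal P(Y)=\int_{[H]}\phi_{W_S}(h)F_Y(h)\,dh .
\]

\begin{proposition}\label{prop:main}
For $1/L\le Y\le L$ we have $\mathcal P(Y)\lle QL^{-1/2}$.
\end{proposition}

This implies Theorem \ref{thm:main}. Indeed, the Euler factors at $p\mid M$ are trivial. So by Rankin--Selberg theory, up to a fixed constant,
\[
 \int_{[H]}\phi_{W_S}F\,|\det|^s=L(1/2+it+s,\pi\times f\times\chi)\prod_{v\in S}Z_v(s).
\]
By \eqref{eq:Z} and convexity, this is $\lle Q(1+|s|)^{4}$ on the lines $\Re s=\pm1/2$. Mellin inversion gives $\mathcal P(Y)\lle Q\min(Y,1/Y)^{1/2}$ for all $Y$. Together with the proposition, we get $\sum_Y\mathcal P(Y)\lle QL^{-1/2}$. By \eqref{eq:Z}, the $L$-value is therefore $\lle Q^{3/2}L^{-1/2}=Q^{3/2-3/20}$.

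From now on $1/L\le Y\le L$.

\section{Applying Cauchy}\label{sec:cauchy}

Fix $\alpha_\infty\in C_c(G_\infty)$ with integral $1$ and small support around the identity. Let
\[
 \alpha=\alpha_\infty\otimes\prod_{p\mid M}1_{K_p}\otimes\sum_\ell\frac{a_\ell}\ell\mathcal T_\ell .
\]
Then $\mathcal A\,\phi_{W_S}(h)=\int_{G(\A)}\alpha(g)\phi_{\pi(g_S)^{-1}W_S}(hg)\,dg$. Therefore $\mathcal A\mathcal P(Y)=\int_{[G]}\phi_{\Xi(g)}(g)\,dg$, where
\[
 \Xi(g)=\int_{[H]}F_Y(h)\sum_{\gamma\in G(\Q)}\alpha(h^{-1}\gamma g)\,\pi\big((h^{-1}\gamma g)_S\big)^{-1}W_S\,dh .
\]
By Lemma \ref{lem:freq}(i), $\Xi(g)$ lies in the subspace of $\pi_S$ fixed by the principal congruence subgroup of level $M$.

Let $\Delta$ act on the $\SO(3)$-type of dimension $2i+1$ by $1+i(i+1)/T^2$. This type has multiplicity at most $2i+1$ in $\pi_\infty$. The vectors of level $p^k$ in $\pi_p$ form a space of dimension $O(p^{3k})$. So the trace of $\Delta^{-2}$ on our subspace is $\lle Q^3$. Also $\|\phi_W\|\ll\|W\|$, as one sees by taking $W$ spherical. Expanding $\Xi(g)$ in an orthonormal eigenbasis of $\Delta$ and applying Cauchy's inequality, we obtain
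\[
 |\mathcal A\mathcal P(Y)|^2\lle Q^3\int_{[G]}\|\Delta\Xi(g)\|^2dg .
\]
Now $\Delta-1$ is $T^{-2}$ times a fixed element of degree two of the enveloping algebra. So by Lemma \ref{lem:freq}(ii), $\Delta\Xi$ is a sum of $O(1)$ functions of the same shape as $\Xi$. In each of them $W_\infty$ is replaced by a standard vector $W^*_\infty$, and $\alpha_\infty$ is multiplied by a bounded continuous function. Unfolding the square of the norm of the largest one gives
\begin{equation}\label{eq:cauchy}
 |\mathcal A\mathcal P(Y)|^2\lle Q^3\mathcal G,\qquad \mathcal G=\frac1{L^2}\sum_{\ell,\ell'}|a_\ell a_{\ell'}|\sum_{\gamma\in H(\Q)\backslash G(\Q)/H(\Q)}|\mathcal O_{\ell,\ell'}(\gamma)|,
\end{equation}
where
\[
 \mathcal O_{\ell,\ell'}(\gamma)=\iint_{[H]^2}F_Y(h_1)\overline{F_Y(h_2)}\sum_{\delta\in H(\Q)\gamma H(\Q)}(k_S\otimes\varphi_{\ell,\ell'})(h_1^{-1}\delta h_2)\,dh_1dh_2 .
\]
Here $|k_S|\ll|\fm|1_{\mathcal J}$, for a bounded set $\mathcal J\subset G_S$ on which $|\nu|_\infty\le1/10$. Everything converges absolutely, since $F$ decreases rapidly.

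By \eqref{eq:e} and Lemma \ref{lem:hecke}, only the following double cosets contribute. There are four \emph{degenerate} ones, with $\nu=0$. They are represented by
\[
 1,\qquad u(e_1),\qquad \bar u({}^te_2),\qquad \gamma_0=\bar u({}^te_2)u(e_1).
\]
There is one \emph{regular} double coset for each $\nu=n/j$ with $0<|n|\le j/10$. It is represented by $\gamma_\nu=\bar u({}^te_2)u(-\nu e_2)$, whose stabilizer is the diagonal copy of $\mathbf T$. Our goal is the bound $\mathcal G\lle L/Q$.

\section{The degenerate terms}\label{sec:deg}

\subsection{The identity}
Integrating over the centre and using the Petersson inner product, we get
\[
 \mathcal O_{\ell,\ell'}(1)\ll\int_{H(\A)}|(k_S\otimes\varphi)(h)|\prod_v\frac{|\langle W'_v,h_vW_v'\rangle|}{\|W_v'\|^2}\,dh .
\]
By Cauchy's inequality and Lemmas \ref{lem:cell} and \ref{lem:coef}, the places in $S$ give $\lle Q^{-1}$. If $\ell\ne\ell'$, each prime $p\mid j$ gives $1+p^{1/2}|\lambda_f(p)|$. If $\ell=\ell'$, we get $O(\ell^2)$ by Lemma \ref{lem:hecke}. So the contribution to $\mathcal G$ is
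\begin{equation}\label{eq:id}
 \lle\frac1{QL^2}\Big(\sum_\ell|a_\ell|(1+\ell^{1/2}|\lambda_f(\ell)|)\Big)^2+\frac{\mathcal A}Q\lle\frac LQ .
\end{equation}

\subsection{The two parabolic terms}
The stabilizer of $u(e_1)$ is the stabilizer of $e_1$ in $H$. Unfolding with the Fourier expansion of $F$ gives
\[
 \mathcal O_{\ell,\ell'}(u(e_1))=\int_{N(\A)\backslash H(\A)}\int_{H(\A)}(k_S\otimes\varphi)(u(b)h)\,W'(h_1)\overline{W'(h_1h)}\,V_1\,dh\,dh_1 .
\]
Here $b=h_1^{-1}e_1$, and $V_1$ is the product of the two cutoffs. These force $|\det h_1|\asymp Y$ and $|\det h|\asymp1$. Write $h_1=z\,a(y)\kappa$ with $z$ central. Then $dh_1\asymp|\det h_1|\,d^\times y\,db$ and $|y|=\|b\|^{-2}|\det h_1|^{-1}\ge Q^{-O(1)}$.

By Rankin's trick and \eqref{eq:l4}, the integral over the components of $y$ outside $S$ is $\lle(1+|y|_S)^\varepsilon$. At the places in $S$ we apply Cauchy's inequality in $(b,h)$, keeping the $y$-integral inside. Lemmas \ref{lem:coef} and \ref{lem:cell} give $Q^{-3/2}\cdot Q^{-1/2}$. Since $|\det h|\asymp1$ also outside $S$, we obtain
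\[
 \mathcal O_{\ell,\ell'}(u(e_1))\lle YQ^{-2}\iint\varphi(u(b)h)|\det h|^{-1/2}dh\,db .
\]
The last integral is a character of the Hecke algebra. Its value on both $\mathcal T_\ell$ and $\mathcal T_\ell^*$ is $\ell^{3/2}+\ell+\ell^{1/2}$, so it is $O(L^3)$.

The term $\bar u({}^te_2)$ is treated in the same way, with $c={}^te_2h_1$ in place of $b$. Now $Y$ and $|\det h|$ are replaced by their reciprocals, and we use the second bound in \eqref{eq:coef}. As $\sum|a_\ell|\ll L$, the two terms contribute to $\mathcal G$
\begin{equation}\label{eq:par}
 \lle(Y+Y^{-1})L^3Q^{-2}\ll L^4Q^{-2}.
\end{equation}

\subsection{The unipotent term}
The stabilizer of $\gamma_0$ is $N$. With $b=h_1^{-1}e_1$ and $c={}^te_2h_1$, we find that $\mathcal O_{\ell,\ell'}(\gamma_0)$ equals
\[
 \int_{N(\A)\backslash H(\A)}\int_{H(\A)}(k_S\otimes\varphi)(\bar u(c)u(b)h)\sum_{m\in\Q^\times}W'(a(m)h_1)\overline{W'(a(m)h_1h)}\,V_1\,dh\,dh_1 .
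\]
Write $h_1=\diag(a_1,a_2)\kappa$, and put $\delta_v=|a_2/a_1|_v=\|b\|_v\|c\|_v$. This is the density of $dh_1$ at $v$.

Let $\mathfrak a(m)$ be the integral of the absolute values over the places outside $S$. By Cauchy's inequality and symmetry, we may replace the product of Whittaker functions in it by $|W'(a(m)h_1)|^2$. At $p\notin S$ we have $\|e\|=\max(1,\|b\|)\max(1,\|c\|)\ge\max(1,\delta_p)$. So by Lemma \ref{lem:hecke}, we have $\delta_p=|i/j|_p$ for a positive integer $i$ prime to $M$, and $m=m_1/j$ with $m_1\in i\Z[1/M]$. Summing over $a_1,a_2$ gives
\[
 \mathfrak a(m)\ll\frac j{m_1^\flat}\sum_{i\mid m_1^\flat}i^\varepsilon(i,j)\,|\lambda_f(m_1^\flat/i)|^2\lle j\sum_{j_1\mid(j,m_1^\flat)}\frac{\Lambda(m_1^\flat/j_1)}{m_1^\flat/j_1},
\]
where $\Lambda(n)=n^\varepsilon\sum_{d\mid n}|\lambda_f(d)|^2$.

At the places in $S$ the variables $b,c,h$ are bounded. Fix $a_1,a_2$ there, and let $\delta=\prod_{v\in S}\delta_v$. We apply Lemma \ref{lem:cell} to the measure with mass $\mathfrak a(m)$ at $y=ma_1/a_2$. For each $j_1$ put
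\[
 m_2=\frac{m_1}{j_1}\prod_{p\mid M}C_p\delta_p,\qquad X=\frac{jQ\delta}{j_1}.
\]
On the support of $\rho$ the number $m_2$ is an integer, and $\rho(y)=(m_2^\flat/X)^{1/2}(1+|m_2|/X)^{-10}$. Each cell $I$ contains $O(1+X/Q)$ values of $m_2$. So by Cauchy's inequality and \eqref{eq:l4}, the right side in Lemma \ref{lem:cell} is
\[
 \lle\sum_{j_1\mid j}\Big(1+\frac XQ\Big)\frac{j^2}X\sum_{m_2\ne0}\frac{\Lambda(m_2^\flat)^2}{m_2^\flat}\Big(1+\frac{|m_2|}X\Big)^{-20}\lle\frac{j^2}{Q\delta}.
\]

For fixed $c$, the vector $b$ runs over a line. By Lemma \ref{lem:coef}, the mean of $\int|\fm_v|^2dh$ over $\|b\|_v\asymp\beta_v$ is $\ll\min(C_v^{-1},C_v^{-2}\beta_v^{-1})\le C_v^{-2+\varepsilon}\beta_v^{-1+\varepsilon}$. Apply Cauchy's inequality in each dyadic range $\|b\|_v\asymp\beta_v$, $\|c\|_v\asymp\beta_v'$. We get
\begin{equation}\label{eq:uni}
 \mathcal O_{\ell,\ell'}(\gamma_0)\lle jQ^{-3/2}\prod_{v\in S}\sum_{\beta_v,\beta'_v}\beta_v^{\varepsilon/2}\beta_v'^{\,1/2}\lle L^2Q^{-3/2}.
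\end{equation}
The contribution to $\mathcal G$ satisfies the same bound.

\section{A fourth moment}\label{sec:fourth}

Write $h\in H_v$ as $z\,a(y)\nn(u)\kappa$, so that $dh=d^\times z\,d^\times y\,du\,d\kappa$. Put
\[
 d_v(h)=\|(u,1)\|=\|h^{-1}e_1\|\,\|h^{-1}e_2\|\,|\det h|=\|h^{-1}E_{22}h\| .
\]
A \emph{scale} is a tuple $\varrho=(\varrho_v)_{v\in S}$ with $\varrho_v\le1$, where $\varrho_p$ is a power of $p$ and $\varrho_\infty$ is a power of $2$. Let $|\varrho|=\prod\varrho_v$. Define $\mu_\varrho$ on $\Q_S^\times$ as a product. Its factor at $p$ is the characteristic function of the units with $|\xi-1|\le\varrho_p$. Its factor at $\infty$ is $\mu_0((\xi-1)/\varrho_\infty)$, where $\mu_0$ is a fixed smooth bump function on $[-1/4,1/4]$, equal to $1$ near $0$. Put
\[
 \|\phi\|_\varrho^4=|\varrho|^{-3}\int\Big|\int(\mu_\varrho\phi)(\xi)\,(\mu_\varrho\phi)(r/\xi)\,d^\times\xi\Big|^2d^\times r .
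\]
Thus $\|\phi\|_\varrho$ is a normalized $L^4$-norm of the Mellin transform of $\mu_\varrho\phi$. Let
\[
 \mathcal U_\varrho(g)=\int_{\Q^\times\backslash\A^\times}\big\|\xi\mapsto\ff(a(y\xi)g)\big\|_\varrho^4\,d^\times y .
\]
This depends only on the coordinate $u$ of $g$, and at a prime $p$ only on $d_p(g)$. For $(q,M)=1$ choose $u^S\in\A^S$ with $\prod_{p\notin S}d_p=q$. Put $\mathcal V_\varrho(q)=\int\mathcal U_\varrho(\nn(u))\,du_S$. The integral is over $d_p\le C_p/\varrho_p$ and $d_\infty\le A_0T/\varrho_\infty$, with a large constant $A_0$.

\begin{proposition}\label{prop:fourth}
For $1\le J\ll Q^{3/5}$ and any scale $\varrho$,
\[
 \sum_{q\le J|\varrho|}q\,\mathcal V_\varrho(q)\lle Q\,(1+JQ^{-1/5}).
\]
\end{proposition}

\subsection{Involutions}
For $x,y$ in the plane let $xy=(x_1y_1,\,x_1y_2+x_2y_1,\,x_2y_2)$. Then $\|xy\|\asymp\|x\|\|y\|$, with equality at a prime. We identify a matrix $\sigma$ of trace zero with the vector $(\sigma_{21},-\sigma_{11},-\sigma_{12})$, so that
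\[
 y\wedge\sigma x=\sigma\cdot xy .
\]
Let $\Sigma_v$ be the set of such $\sigma$ with $\|\sigma\|=1$ whose determinant is a unit. At $\infty$ we require instead that $|\det\sigma|$ exceeds a small constant. We give $\Sigma=\prod_{v\in S}\Sigma_v$ the measure of the product of unit spheres.

Let $S'\subset S$. Let $\fc'$ be an idele, trivial outside $S'$, such that $C_v'=|\fc'|_v$ satisfies $1\le C'_p\le C_p$ and $1\le C_\infty'\ll T$. Put $Q'=\prod C_v'$. We represent $P\in\mathbb P^1(\Q_{S'})$ by unit vectors, and choose $\kappa_P\in K'_{S'}$ with $\kappa_Pe_2=P$. Given $h\in H(\A)$, consider two functions
\[
 v_i(P)=\vartheta_i(P_\infty)\,\ff_{w_i}(h\kappa_Pa(\fc'^{-1})),
\]
where $\vartheta_i$ is smooth (and is absent if $\infty\notin S'$). Let $B$ run over the residue classes of $\mathbb P^1$ modulo all squarefree $M_1$ composed of primes in $S'$. Put
\[
 \mathcal R_B(\sigma)=\int_Bv_1(P)v_2(\sigma P)\frac{dP}{\|\sigma P\|},\qquad \Phi(\sigma)=\sum_B\ \sup_{\substack{\sigma'\in\Sigma\\ \|\sigma'-\sigma\|_v\le1/C_v}}|\mathcal R_B(\sigma')|^2 .
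\]

\begin{lemma}\label{lem:radon}
We have $\Phi\lle1$ and $\int_\Sigma\Phi\lle1/Q'$, uniformly in $h$. The constants are controlled by continuous seminorms of the $w_i$ and $\vartheta_i$.
\end{lemma}

\begin{proof}
The first bound is trivial. Near a point $P_0$ we can write $\kappa_P=\kappa_{P_0}\nn(z)\beta$, with $\beta$ bounded and lower triangular. Conjugation by $a(\fc')$ keeps $\beta$ bounded. So $\beta$ has no effect at a prime, and at $\infty$ it can be separated by a Fourier expansion. Lemma \ref{lem:horo} now shows that the mean of $v_i$ over a box with sides $\eta_v$, taken with a smooth weight at $\infty$, is
\begin{equation}\label{eq:mean}
 \lle\prod_{v\in S'}\max(1,C'_v\eta_v)^{-1/4}.
\end{equation}
A derivative of $v_2$ at $\infty$ is $C'_\infty$ times a sum of functions of the same kind. So by Sobolev's inequality we may drop the supremum.

We have $\mathcal R_B(\sigma)=\int_B\int v_1(P_1)v_2(P_2)\,\delta(\sigma\cdot P_1P_2)\,dP_2\,dP_1$, where $\delta$ is the Dirac measure. Integrating over the full unit spheres gives
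\[
 \int_\Sigma|\mathcal R_B|^2\lle\int_{P_1,P_3\in B}\int_{P_2,P_4}\frac{v_1(P_1)v_2(P_2)\overline{v_1(P_3)v_2(P_4)}}{\prod_{v\in S'}\|P_1P_2\wedge P_3P_4\|_v}.
\]
At each place decompose the kernel dyadically, into pieces of size $1/\eta$ supported where $\|P_1P_2\wedge P_3P_4\|\ll\eta$. At a prime these are multiples of the characteristic functions of $\|\cdot\|\le\eta$. Each piece is smooth, or constant, at scale $\eta$ in all four variables. Its support has measure $O(\eta^2n(\eta))$, where $n(\eta)$ is the number of scales between $\eta$ and $1$. Indeed, on the support $|P_1\wedge P_3|\,|P_2\wedge P_3|\ll\eta$, and $P_4$ is determined to within $O(\eta)$ by the other three points. Applying \eqref{eq:mean} in each variable gives
\[
 \lle\prod_{v\in S'}\sum_\eta\frac{\eta\,n(\eta)}{\max(1,C'_v\eta)}\lle\frac1{Q'} .
\]
The same bound holds for the sum over the classes $B$ modulo $M_1$, because they are disjoint. The only change occurs when $p\mid M_1$ and $\eta_p=1$. There we apply \eqref{eq:mean} to $P_1$ and $P_3$ with side $1/p$. This loses $p^{1/2}$, while the condition $P_1\equiv P_3$ gains $1/p$.
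\end{proof}

\subsection{A counting lemma}
Let $\Lambda\subset\R^2$ be a lattice of covolume one, with identifications $\Lambda\otimes\Z_p\cong\Z_p^2$. Let $\fy^{-1/2}$ be the length of its shortest vector, and assume that $\fy\le Q^{O(1)}$. For $\sigma\in\Sigma$ let $r(\sigma)$ be the number of pairs of primitive vectors $x,y\in\Lambda$ with
\begin{equation}\label{eq:incid}
 \|x\|_\infty\|y\|_\infty\le J,\qquad |y\wedge\sigma x|_v\le\|x\|_v\|y\|_v/C_v\quad(v\in S).
\end{equation}

\begin{lemma}\label{lem:count}
Let $1\le J\ll Q^{3/5}$ and $R=1+JQ^{-1/5}$. If $0\le\Phi\le1$ on $\Sigma$, then
\[
 Q\int_\Sigma\Phi(\sigma)r(\sigma)\,d\sigma\lle\fy R\Big(1+Q\int_\Sigma\Phi\Big).
\]
\end{lemma}

\begin{proof}
The products $xy$ generate a lattice $\Lambda_2$ of covolume one. Its dual $\Lambda_2^*$ consists of the endomorphisms of $\Lambda$ of trace zero. Both have successive minima $\asymp\fy^{-1},1,\fy$. For primitive $\tau\in\Lambda_2^*$, let $r_\tau(\sigma)$ count the pairs in \eqref{eq:incid} with $\tau\cdot xy=0$. Norms without a subscript are archimedean.

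\emph{Step 1: the pairs on one plane.} Suppose that $\det\tau\ne0$. Then $\tau x=\pm gy$ for some positive $g\mid\det\tau$, and $x$ lies in a sublattice of index $g$. For dyadic $X$, the region $\|x\|\le X$, $\|\tau x\|\ll gJ/X$ has area $O(gJ/\|\tau\|)$. So by \eqref{eq:lattice}, for $\|\tau\|\le Q^{O(1)}$,
\begin{equation}\label{eq:r1}
 r_\tau(\sigma)\le\#\{(x,y):\|x\|\|y\|\le J,\ \tau\cdot xy=0\}\lle1+J/\|\tau\| .
\end{equation}

For a second bound put $\Delta(\sigma,\tau)=\prod_{v\in S}\Delta_v$, where $\Delta_v=\max(1,C_v\|\sigma\wedge\tau\|_v/\|\tau\|_v)$. By symmetry we may assume that $\|x\|\le J^{1/2}$. Up to sign and order, the coefficients of the quadratic form $x\mapsto\sigma x\wedge\tau x$ are the entries of $\sigma\wedge\tau$. By \eqref{eq:incid} its value is $O(\|\tau\|_v\|x\|_v^2/C_v)$ at $v$. Factoring the form, we see that the direction of $x$ lies in one of two balls of radius $O(\Delta_v^{-1/2})$. So \eqref{eq:lattice} gives
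\begin{equation}\label{eq:r2}
 r_\tau(\sigma)\lle1+J\Delta(\sigma,\tau)^{-1/2}.
\end{equation}

If $\det\tau=0$, then one of $x,y$ equals $\pm x_0$, where $\|x_0\|^2\asymp\|\tau\|$. The other lies within $O(1/C_v)$ of the direction $\sigma x_0$ at each $v\in S$. Hence $r_\tau(\sigma)\ll1+J^2/(Q\|\tau\|)$. This is $O(1+J/\|\tau\|)$, and it is also $O(\fy R)$.

Call $(\sigma,\tau)$ \emph{exceptional} if $\det\tau\ne0$, $\|\tau\|\le J/R$ and $\Delta(\sigma,\tau)\le(J/R)^2$. We have shown that $r_\tau(\sigma)\lle\fy R$ in all other cases.

\emph{Step 2: covering by planes.} Fix $\sigma$. The products $xy$ from \eqref{eq:incid} lie in the lattice $\Gamma=\{\ww\in\Lambda_2:\sigma\cdot\ww\equiv0\bmod M\}$, which has index $M$. They also lie in the body $\mathcal B=\{\|\ww\|\le2J,\ |\sigma_\infty\cdot\ww|\le J/T\}$. In a reduced basis of $\Gamma$, the body $\mathcal B$ lies in a box $|w_i|\le N_i$, where $N_1\le N_2\le N_3$ and $\mathcal N=N_1N_2N_3\ll J^3/Q\ll R^2$.

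We claim that there are $O(R)$ non-zero vectors $\tau'\in\Gamma^*$, each satisfying $\tau'\cdot\ww\ll R$ on $\mathcal B$, such that every point of $\Gamma\cap\mathcal B$ is orthogonal to one of them. If $N_1<1$, take $(1,0,0)$. If $N_1\ge1$ and $N_3>N_1N_2$, take all $\tau'$ with $|\tau_1'|\le N_2$, $|\tau_2'|\le N_1$ and $\tau_3'=0$. Otherwise take all $\tau'$ with $|\tau_i'|\le10\mathcal N^{1/2}/N_i$, which suffices by the pigeonhole principle.

Now $\Gamma^*=\Lambda_2^*+\Z\sigma/M$, where $\sigma$ stands for a lift of $\sigma\bmod M$. So each $\tau'$ is an integer multiple of $\tau/M_1$, where $M_1\mid M$ and $\tau\in\Lambda_2^*$ is primitive and proportional to $\sigma$ modulo $M_1$. The bound on $\mathcal B$ gives $\|\tau\|\le Q^{O(1)}$ and $\|\tau\wedge\sigma_\infty\|\ll M_1R/J$.

Fix $M_1$ and consider those $\tau$ with $\|\tau\|\asymp X$. They lie in a tube of length $O(X)$ and radius $O(M_1R/J)$, and in a lattice of covolume $M_1^2$. The wedge product of two vectors of this lattice lies in $M_1\Lambda_2$, so its plane sublattices have covolume $\gg M_1/\fy$. According as these $\tau$ span a line, a plane or the whole space, their number is $O(1)$, $O(\fy XR/J)$ or $O(XR^2/J^2)$. In all cases it is $O(1+\fy XR/J)$.

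If $\fy XR/J\ge1$, we use $r_\tau\lle1+J/X$, together with the fact that there are $O(R)$ planes in all. Otherwise there are only $O(1)$ planes, and we use the conclusion of Step 1. This gives
\begin{equation}\label{eq:rsplit}
 r(\sigma)\lle\fy R+\sum_{\tau:\ (\sigma,\tau)\text{ exceptional}}r_\tau(\sigma).
\end{equation}

\emph{Step 3: the exceptional planes.} Fix $\tau$ and a pair $(x,y)$ with $\tau\cdot xy=0$. The $\sigma$ that satisfy \eqref{eq:incid}, and for which the $\Delta_v$ have given dyadic sizes, form a set of measure $\lle\Delta/Q^2$. An invertible $\tau$ has $\|\tau\|\gg1$, and there are $O(\fy X^3)$ of them with $\|\tau\|\le X$. By \eqref{eq:r1}, the integral of the last sum in \eqref{eq:rsplit}, multiplied by $Q$, is therefore
\[
 \lle\frac{(J/R)^2}{Q}\sum_{\substack{\|\tau\|\le J/R\\ \det\tau\neq0}}\frac J{\|\tau\|}\ll\frac{\fy J(J/R)^4}Q\le\fy JQ^{-1/5}\le\fy R .\qedhere
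\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:fourth}}
Up to a factor $Q^\varepsilon$, the left side is $\int\mathcal U_\varrho(\nn(u))\,du$, over the adeles $u$ in the stated range at $S$ with $\prod_{p\notin S}d_p\le J|\varrho|$. We may fix the values $d_p=D_p$ for $p\mid M$, and a dyadic range $D_\infty\le d_\infty<2D_\infty$.

Let $S'=\{v\in S:D_v\varrho_v\ge2\}$, and choose $\fc'$ with $C'_v=D_v\varrho_v$ for $v\in S'$. By H\"older's inequality we may restrict $\xi$ to $\Q_{S'}^\times$ in the definition of $\mathcal U_\varrho$, absorbing its other components into $y$. Substitute $u=\fc'u'$. Then $\nn(u)=a(\fc')\nn(u')a(\fc'^{-1})$, and $|u'|_v\asymp1/\varrho_v$ for $v\in S'$. Our integral becomes
\begin{equation}\label{eq:unfolded}
 \lle Q'\int\mathcal E(h)\,dh,\qquad\mathcal E(h)=\big\|\xi\mapsto\ff\big(h\kappa^{-1}\nn((\xi-1)u')a(\xi)a(\fc'^{-1})\big)\big\|^4_\varrho .
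\end{equation}
Here $h=a(y)\nn(u')\kappa$ runs over a subset of $\mathbf T(\Q)\backslash\PGL_2(\A)$ on which $\prod_vd_v(h)\ll J$.

Let $P(\xi)=\kappa^{-1}\nn((\xi-1)u')e_2\in\mathbb P^1$. A direct computation shows that $P(r/\xi)=\sigma_sP(\xi)$, where
\[
 \sigma_s=\kappa^{-1}\begin{pmatrix}-1&s\\1/u'&1\end{pmatrix}\kappa,\qquad s=(r-1)u',\qquad\det\sigma_s=-r .
\]
This involution exchanges the directions $h^{-1}e_1$ and $h^{-1}e_2$. On the support of the integral $s$ is bounded, so $\sigma_s$ lies in $\Sigma_v$ after normalization. We have $d^\times r\asymp\varrho_v\,ds$ and $d^\times\xi\asymp\varrho_v\,dP$.

At a prime, $P(\xi)$ runs over the complement of the residue classes of $h^{-1}e_1$ and $h^{-1}e_2$. We remove this restriction by inclusion--exclusion. At $\infty$ write $\kappa^{-1}\nn((\xi-1)u')a(\xi)=\kappa_{P(\xi)}\beta$, with $\beta$ bounded and lower triangular. The vector $a(\fc')\beta a(\fc'^{-1})W_\infty^\circ$ is a smooth function of $\beta$, uniformly in $\fc'$. Expand it in a Fourier series in $\beta$, and do the same at $r/\xi$. Then expand the remaining smooth amplitude in a Fourier series in $P$.

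This expresses the inner integral in $\mathcal E(h)$ as a rapidly convergent combination of integrals $\mathcal R_B(\sigma_s)$. The coefficients are bounded uniformly in $u'$, $\kappa$ and $s$. The functions $v_i$ depend only on the class of $h$ modulo $H(\Q)$. Let $\Phi_h$ be the corresponding weighted sum of the functions $\Phi$. By Lemma \ref{lem:radon}, $\Phi_h\lle1$ and $\int\Phi_h\lle1/Q'$. Thickening the curve $\sigma_s$ by $1/C_v$ gives
\[
 \mathcal E(h)\lle Q\int\Phi_h(\sigma)\,d\sigma ,
\]
where $\sigma\in\Sigma$ is subject to the second condition in \eqref{eq:incid}, with $x=h^{-1}e_1$ and $y=h^{-1}e_2$. Here we used that for $v\in S\setminus S'$ the function $\Phi_h$ does not depend on $\sigma_v$, while the condition defines a subset of $\Sigma_v$ of measure $\gg1/C_v$.

Now fold \eqref{eq:unfolded} into an integral over $\PGL_2(\Q)\backslash\PGL_2(\A)$. A point of this space is a lattice $\Lambda$ as in Lemma \ref{lem:count}. The cosets $\mathbf T(\Q)\backslash\PGL_2(\Q)$ correspond to pairs of non-proportional primitive vectors $x,y\in\Lambda$ up to sign, and $\prod_vd_v=\|x\|_\infty\|y\|_\infty$ by the product formula. The range $\fy>Q^{10}$ is negligible, by the rapid decay of $\ff$. Lemma \ref{lem:count} therefore bounds \eqref{eq:unfolded} by
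\[
 \lle Q'\cdot\frac Q{Q'}\,(1+JQ^{-1/5})\int_{\fy\le Q^{10}}\fy\,dh\lle Q\,(1+JQ^{-1/5}).
\]
This proves Proposition \ref{prop:fourth}.\qed

\section{The regular terms}\label{sec:reg}

Let $\nu=n/j$ with $0<|n|\le j/10$, and put $g=h_1^{-1}\gamma_\nu h_2$. Then
\begin{equation}\label{eq:reg}
 \mathcal O_{\ell,\ell'}(\gamma_\nu)=\int_{\mathbf T(\A)\backslash H(\A)^2}(k_S\otimes\varphi)(g)\,\Theta(h_1,h_2),
\end{equation}
where
\[
 \Theta(h_1,h_2)=\int_{\Q^\times\backslash\A^\times}F_Y(a(y)h_1)\overline{F_Y(a(y)h_2)}\,d^\times y .
\]
In the coordinates \eqref{eq:e} we have $c={}^te_2h_1$ and $b=-\nu h_1^{-1}e_2$. Hence
\begin{equation}\label{eq:Ed}
 \|E(g)\|=|\nu|\,d(h_1),\qquad\|E(g^{-1})\|=|\nu|\,d(h_2).
\end{equation}
The off-diagonal blocks of $g^{-1}$ have the same norms as those of $g$ if $g\in K_p$, and comparable norms if $g$ is in a compact subset of $G_\infty$. So in these cases $d(h_1)$ and $d(h_2)$ are equal, or comparable.

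\subsection{The local factor}
Put $\mathcal D(\nu)=|\nu|_S\int_{\mathbf T_S\backslash H_S^2}|\fm(g)|^21_{\mathcal J}(g)$.

\begin{lemma}\label{lem:D}
Let $\mathcal X$ be a set of such fractions $\nu$. Suppose that every box $\prod_{v\in S}\{|\nu-\nu_v|_v\le1/C_v\}$ contains at most $B$ of them. Then $\sum_{\nu\in\mathcal X}\mathcal D(\nu)\lle BQ^{-2}$.
\end{lemma}

\begin{proof}
The Haar measure on $G_v$ is proportional to $dc\,db\,dh$. For $h_1=z\,\nn(u)\kappa$ we have $db\,dc\asymp|\nu|\,d\nu\,d^\times z\,du\,d\kappa$. So the local factor of $\mathcal D$ at $v$ is comparable to the density of the image of $|\fm_v|^21_{\mathcal J_v}dg$ under $\nu$. We may replace $1_{\mathcal J_\infty}$ by a continuous majorant, which makes the density continuous for $\nu\ne0,1$.

We compute this density in the coordinates $g=\kappa u(b)h$, with $\kappa\in K_v$ and $b,h$ bounded. Put $d'=(\kappa^{-1})_{33}$ and $c'=(\kappa_{31},\kappa_{32})$. Then $1-\nu(g)=d'(\kappa_{33}+c'b)$ is an affine function of $b$, whose gradient has norm $|d'|\|c'\|$. Thickening its level lines by $1/C_v$, we bound the density by
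\[
 \ll C_v\int_{K_v}\frac{1}{|d'|\,\|c'\|}\int_{|\nu(\kappa u(b))-\nu|\ll1/C_v}\mathfrak M_v(\kappa u(b))\,db\,d\kappa .
\]
Here we may restrict to $|d'|\gg|1-\nu|_v$. Since $|1-\nu|_S\ge1/Q$, we may insert the factor $\prod_v|d'|_v^\varepsilon$ at a cost $Q^\varepsilon$. The function $|d'|^{\varepsilon-1}\|c'\|^{-1}$ has bounded integral over $K_v$, because $d'$ and $c'$ cannot both be small. Now multiply over $v$ and sum over $\nu$. Each $(\kappa,b)$ is counted $\lle B$ times, so \eqref{eq:coef} gives $\lle Q\cdot B\cdot Q^{-3}$.
\end{proof}

\subsection{The global factor}
Put $q_i=\prod_{p\notin S}d_p(h_i)$.

\begin{lemma}\label{lem:Theta}
Fix the components of $h_1,h_2$ outside $S$. Then
\[
 \int_{\mathbf T_S\backslash H_S^2}|\Theta|^21_{\mathcal J}(g)\lle\frac1Q\sum_{|\varrho|\gg|\nu|_S}\mathcal V_\varrho(q_1)^{1/2}\mathcal V_\varrho(q_2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Split the integral according to the scale $\varrho$ with $d_p(h_i)=1/\varrho_p$ and $d_\infty(h_i)\asymp1/\varrho_\infty$. By \eqref{eq:Ed} we have $|\varrho|\gg|\nu|_S$. By \eqref{eq:e}, the central coordinate of $h_1$ satisfies $|\nu|_v\ll|z|_v\ll|1-\nu|_v^{-1}$. So this part of the domain has volume $\lle1/|\varrho|$. The same is true after $h_1$ and $h_2$ are translated on the right by bounded elements. We may therefore average over such translations. It suffices to show that the average of $|\Theta|^2$ is $\lle|\varrho|Q^{-1}\mathcal V_\varrho(q_1)^{1/2}\mathcal V_\varrho(q_2)^{1/2}$.

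Let $\mu'$ be a narrower cutoff of the same kind as $\mu_\varrho$, such that $\mu_\varrho=1$ on $(\operatorname{supp}\mu')^2$. For $\xi_1\in\operatorname{supp}\mu'$, replacing $h_1$ by $a(\xi_1)h_1$ is a bounded right translation. In $\Theta$ replace $y$ by $y\xi$, and average over $\xi$ with the weight $\mu'$. The variable $y$ is confined to a set of measure $O(1)$, and the $\xi$-integral is a convolution evaluated at $\xi_1$. Apply Cauchy's inequality in $y$, Plancherel's formula in $\xi_1$, and Cauchy's inequality twice more. We get
\[
 \frac1{|\varrho|}\int|\Theta(a(\xi_1)h_1,h_2)|^2\mu'(\xi_1)\,d^\times\xi_1\lle\mathcal U_\varrho(h_1a(\fc^{-1}))^{1/2}\,\mathcal U_\varrho(h_2a(\fc^{-1}))^{1/2}.
\]
Here we used that $\omega$ only shifts the Mellin transforms, while $\mu'$ and $V$ convolve them with kernels of bounded $L^1$-norm.

Next replace $h_i$ by $h_ix_i$, and average independently over $x_i\in\mathcal H$. We have $d_v(h_ix_ia(\fc^{-1}))\asymp C_v\theta_1\theta_2/\varrho_v$, with equality at primes. Here $\theta_m$ is the larger of $1/C_v$ and the size of the first coordinate of a unit vector along $(h_ix_i)^{-1}e_m$. So this quantity lies in the range defining $\mathcal V_\varrho$, and it is at most $D_v$ with probability $O((D_v\varrho_v/C_v)^{1/2})$.

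At $\infty$ we may further replace $x_i$ by $x_ia(\fc^{-1})\beta a(\fc)$, with $\beta$ bounded and upper triangular. This moves $h_ix_ia(\fc^{-1})$ over a hyperbolic ball of fixed radius. It therefore spreads the coordinate $u$ with density $O(1/d_\infty)$. At a prime, the set of $u$ with $d_p=D_p$ has measure $\asymp D_p$. Summing over dyadic values $D_v$, with product $D$, we find that the average of $\mathcal U_\varrho(h_ix_ia(\fc^{-1}))^{1/2}$ is
\[
 \lle\sum_{(D_v)}\Big(\frac{D|\varrho|}Q\Big)^{1/2}\Big(\frac{\mathcal V_\varrho(q_i)}D\Big)^{1/2}\lle\Big(\frac{|\varrho|\,\mathcal V_\varrho(q_i)}Q\Big)^{1/2}.\qedhere
\]
\end{proof}

With a large constant $A_1$, put
\[
 \mathcal W_J(n)=\frac1Q\sum_{q\mid n^\flat}\frac q{n^\flat}\sum_{\varrho:\ q\le A_1J|\varrho|}q\,\mathcal V_\varrho(q).
\]
For fixed $q$, the sum of $q/n^\flat$ over the multiples $n$ of $q$ with $0<|n|\le Q$ is $\lle1$. So Proposition \ref{prop:fourth} gives
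\begin{equation}\label{eq:W}
 \sum_{0<|n|\le Q}\mathcal W_{L^2}(n)\lle Q^{2/5},\qquad\sum_{0<|n|\le Q}\mathcal W_L(n)\lle Q^{1/10}.
\end{equation}
Since $|n|<L^2$, either $(n,j)=1$, or exactly one prime $p\mid j$ divides $n$, and then $p\Vert n$. In the second case put
\[
 \mathcal W'(p,n)=\mathcal W_{L^2}(n)+\big(L\,\mathcal W_{L^2}(n)\mathcal W_L(n/p)\big)^{1/2}.
\]
By \eqref{eq:W} and Cauchy's inequality,
\begin{equation}\label{eq:Wp}
 \sum_\ell\sum_{\substack{0<|n|<L^2\\\ell\mid n}}\mathcal W'(\ell,n)\lle Q^{2/5}+(L\cdot Q^{2/5}\cdot LQ^{1/10})^{1/2}\ll Q^{11/20}\le L^2 .
\end{equation}

\begin{lemma}\label{lem:orb}
If $(n,j)=1$, then $|\mathcal O_{\ell,\ell'}(\gamma_\nu)|^2\lle L^2\mathcal D(\nu)\mathcal W_{L^2}(n)$. If $p\mid(n,j)$, the same holds with $\mathcal W'(p,n)$ in place of $\mathcal W_{L^2}(n)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Ed} and Lemma \ref{lem:hecke}, both $q_1$ and $q_2$ divide $n^\flat$. Let $\mathfrak v(q_1,q_2)$ be the integral of $\varphi(g)$ over the part of $\mathbf T(\A^S)\backslash H(\A^S)^2$ with given $q_1,q_2$. Note that $|\nu|_S=n^\flat/j$. We apply Cauchy's inequality in \eqref{eq:reg} at the places in $S$, and use Lemma \ref{lem:Theta}. This gives
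\begin{equation}\label{eq:orb}
 |\mathcal O_{\ell,\ell'}(\gamma_\nu)|^2\lle\frac{j\,\mathcal D(\nu)}{Qn^\flat}\sum_{q_1,q_2\mid n^\flat}\mathfrak v(q_1,q_2)^2\sum_{|\varrho|\gg n^\flat/j}\mathcal V_\varrho(q_1)^{1/2}\mathcal V_\varrho(q_2)^{1/2}.
\end{equation}

At $p\nmid jM$ we have $d_p(h_1)=d_p(h_2)$. By \eqref{eq:e}, the central coordinate of $h_1$ has at most $1+v_p(n(j-n))$ possible valuations. So the local factor of $\mathfrak v$ is at most $d_p(h_1)$ times this number.

At $p\mid j$ the valuations of all the diagonal coordinates take $O(1)$ values. Moreover $\varphi_p(g)\le1$: this can fail only if $\ell=\ell'$ and $g\in K_p$, which would force $j\mid n$. So the local factor is $O(d_p(h_1)d_p(h_2))$. If $d_p(h_1)=p$, then $\|e(g)\|=|j|_p^{-1}$, and Lemma \ref{lem:hecke} improves the bound to $O(p)$.

Thus $\mathfrak v(q,q)\lle q$, and the terms $q_1=q_2$ in \eqref{eq:orb} give $\mathcal W_{L^2}(n)$. The only other terms have $p\mid(n,j)$ and $\{q_1,q_2\}=\{q,pq\}$. For these $\mathfrak v\lle pq$ and $q\ll L|\varrho|$, so they give the second term of $\mathcal W'(p,n)$.
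\end{proof}

\subsection{Summing over the amplifier}
We split the regular part of $\mathcal G$ into three pieces.

\emph{Case \textup{(a)}: $\ell\ne\ell'$ and $(n,j)=1$.} The fraction $\nu$ determines $n$ and $\{\ell,\ell'\}$. The primitive vectors $(n,j)$ with $n/j$ in a given box lie in a lattice of index $M$, and in a convex region of area $O(L^4/T)$. By \eqref{eq:lattice}, Lemma \ref{lem:D} applies with $B\ll L^4/Q=Q^{1/5}$. By Lemma \ref{lem:orb}, Cauchy's inequality and \eqref{eq:W}, the contribution to $\mathcal G$ is
\begin{equation}\label{eq:a}
 \lle\frac1L\Big(\sum_\nu\mathcal D(\nu)\Big)^{1/2}\Big(\sum_{\ell,\ell'}|a_\ell a_{\ell'}|^2\sum_n\mathcal W_{L^2}(n)\Big)^{1/2}\lle\frac1L\cdot\frac{Q^{1/10}}Q\cdot LQ^{1/5}=\frac LQ .
\end{equation}

\emph{Case \textup{(b)}: $\ell\ne\ell'$ and $(n,j)>1$.} By symmetry assume that $\ell\mid n$. For fixed $\ell$ the fractions $\nu=(n/\ell)/\ell'$ are reduced and have height $O(L)$. So Lemma \ref{lem:D} applies with $B\ll1$. We use Cauchy's inequality first in $(\ell',n)$ and then in $\ell$. By \eqref{eq:Wp}, the contribution is
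\begin{equation}\label{eq:b}
 \lle\frac1{LQ}\sum_\ell|a_\ell|\Big(\mathcal A\sum_{n:\ \ell\mid n}\mathcal W'(\ell,n)\Big)^{1/2}\lle\frac{\mathcal A}{LQ}\cdot L\ll\frac LQ .
\end{equation}

\emph{Case \textup{(c)}: $\ell=\ell'$.} For fixed $\ell$ the fractions have the common denominator $\ell^2\le Q$, so again $B\ll1$. By \eqref{eq:W} and \eqref{eq:Wp}, the contribution is
\begin{equation}\label{eq:c}
 \lle\frac1{LQ}\sum_\ell|a_\ell|^2\,(Q^{2/5}+L^2)^{1/2}\ll\frac LQ .
\end{equation}

\section{Proof of Proposition \ref{prop:main}}\label{sec:end}

Since $L^3\le Q$, the degenerate contributions \eqref{eq:id}, \eqref{eq:par} and \eqref{eq:uni} are all $\lle L/Q$. So are the regular contributions \eqref{eq:a}, \eqref{eq:b} and \eqref{eq:c}. Hence $\mathcal G\lle L/Q$. By \eqref{eq:cauchy} and \eqref{eq:amp},
\[
 |\mathcal P(Y)|^2\lle\frac{Q^3}{L^2}\cdot\frac LQ=\frac{Q^2}L .
\]
This proves Proposition \ref{prop:main}, and with it Theorem \ref{thm:main}.\qed

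\end{document}
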